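# Needle decomposition and sharp isoperimetry without non-branching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every $\mathsf{CD}^*(K,N)$ space, with no non-branching assumption, the measure decomposes into one-dimensional $\mathsf{CD}(K,N)$ needles along the distance from any closed set. We deduce the Lévy–Gromov–Milman isoperimetric inequality for all such spaces. We then determine the optimal stability exponent in the Lévy–Gromov inequality and in the isoperimetric inequality for $\mathsf{CD}(0,N)$ spaces with Euclidean volume growth. For $N\ge2$, a set of deficit $\delta$ is within $C\delta^{1/N}$ of a metric ball, and $1/N$ cannot be improved. This estimate is new even for smooth manifolds.

## 1. Introduction

Throughout, $(X,d)$ is a complete separable metric space with more than one point, and $m$ is a locally finite Borel measure with full support. We fix $K\in\mathbb R$ and $1<N<\infty$, and put
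$$n=N-1,\qquad \kappa=K/n.$$
The condition $\mathsf{CD}(K,N)$ of Lott–Sturm–Villani [LV, St] implies the reduced condition $\mathsf{CD}^*(K,N)$ of [BS], and the two agree for $K=0$. The perimeter $P(E)$ is the infimum of $\liminf\int|\nabla f_i|\,dm$ over Lipschitz functions $f_i\to1_E$ in $L^1$. It is at most the outer Minkowski content $m^+(E)$.

### Previous results

Klartag [Kl] constructed needle decompositions on weighted manifolds. Cavalletti and Mondino [CM1–CM3] extended them to *essentially non-branching* spaces. For these spaces they proved the isoperimetric inequality of Lévy–Gromov [Gr] and E. Milman [Mi], together with sharp functional inequalities. The non-branching assumption also underlies [CS, CMi, Ket]. It fails for $(\mathbb R^2,\ell^\infty)$ and is not preserved by measured Gromov–Hausdorff limits. Rajala [R1] asked whether it is needed to derive the measure contraction property and the sharp Bishop–Gromov and Poincaré inequalities from $\mathsf{CD}^*(K,N)$.

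Suppose $X$ is $\mathsf{CD}(0,N)$ and $\mathsf{AVR}=\lim_{R\to\infty} m(B_R(x))/(\omega_NR^N)>0$. Balogh and Kristály [BK], following Brendle [Br] and others in the smooth case, proved for bounded $E$ that
$$m^+(E)\ge N(\omega_N\mathsf{AVR})^{1/N}m(E)^{1-1/N}.$$
Cavalletti and Manini [CMa] showed that, in essentially non-branching spaces, bounded extremal sets are balls. See [APPS, APPV] for $\mathsf{RCD}$ spaces. I know of no quantitative version valid for general manifolds of this kind.

For the Lévy–Gromov inequality, Cavalletti, Maggi and Mondino [CMM] proved stability with exponent $N/(N^2+2N-1)$ in essentially non-branching spaces, and $N/(N^2+N-1)$ on manifolds. They left the optimal exponent open.

### New results

A *$\mathsf{CD}(K,N)$ density* is a positive continuous function $h$ on an open interval with $(h^{1/n})''+\kappa h^{1/n}\le0$ in distributions. A *needle from a closed set $S$* is a pair $(\gamma,h)$, where $\gamma:[0,b)\to X$ is a unit-speed geodesic with $d(\gamma_t,S)=t$, and $h$ is a $\mathsf{CD}(K,N)$ density on $(0,b)$. Here $0<b\le\infty$.

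**Theorem A.** *Let $X$ be $\mathsf{CD}^*(K,N)$ and let $S\subset X$ be closed and nonempty. There is a finite measure $\mathfrak q$ on needles from $S$ such that*
$$m|_{X\setminus S}=\int\gamma_\#(h\,dt)\,d\mathfrak q(\gamma,h).$$
*Consequently $X$ satisfies $\mathsf{MCP}(K,N)$ in the sense of [Oh], and the sharp Bishop–Gromov and Bonnet–Myers inequalities.*

Different needles are allowed to overlap.

Let $I_{K,N,D}$ be the infimum of the isoperimetric profiles of $\mathsf{CD}(K,N)$ probability densities on intervals of length at most $D$. This is Milman's model profile [Mi, CM1].

**Theorem B.** *Let $X$ be $\mathsf{CD}^*(K,N)$ with $m(X)=1$ and $\operatorname{diam}X\le D<\infty$. Then every Borel set $E$ satisfies*
$$P(E)\ge I_{K,N,D}(m(E)).$$

The sharp Poincaré, log-Sobolev and Sobolev inequalities for $K>0$ follow (Corollary 9).

For stability we consider two settings.

* **(S)** $X$ is $\mathsf{CD}^*(N-1,N)$, $m(X)=1$, and $w(t)=\sin^nt/\int_0^\pi\sin^n$ on $(0,\pi)$.
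* **(E)** $X$ is $\mathsf{CD}(0,N)$, $\mathsf{AVR}>0$, and $w(t)=N\omega_N\mathsf{AVR}\,t^n$ on $(0,\infty)$.

Extend $w$ by zero, and put $V(t)=\int_0^tw$ and $I=w\circ V^{-1}$. In both cases the sharp inequality is $P(E)\ge I(m(E))$. For $0<m(E)<m(X)$ define
$$\delta(E)=\frac{P(E)}{I(m(E))}-1.$$

**Theorem C.** *Assume (S) or (E), and let $m(E)=v=V(\rho)\in(0,m(X))$. There are $\delta_0,C>0$, depending only on $N$ in case (E) and on $N,v$ in case (S), such that the following hold.*

1. *If $\delta(E)\le\delta_0$, then for some $o\in X$,*
$$m(E\,\Delta\,B_\rho(o))\le C\,m(E)\,\delta(E)^{1/\max\{N,2\}}.$$
2. *If $\delta(E)=0$, then $E=B_\rho(o)$ up to a null set, for a unique $o$. Moreover, $m$ is an average of measures $\gamma_\#(w\,dt)$ over geodesics from $o$, of length $\pi$ in case (S) and of infinite length in case (E).*
3. *For every real $N\ge2$, the exponent $1/N$ is optimal in both settings. This remains true for $\mathsf{RCD}$ spaces, and when balls of any radius are allowed.*

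Part 2 in case (E) is the main theorem of [CMa], with both the non-branching and the boundedness hypotheses removed. Part 3 shows that the Euclidean exponent $1/2$ of [FMP] fails for $N>2$.

I do not claim localization of an arbitrary zero-mean constraint, nor optimality of the exponent for $N<2$. The curvature condition is used globally: in branching spaces its local version is strictly weaker [R2].

### Method

When geodesics branch, one must decide how mass flows from one level of a distance function to the next. We choose the flow whose expansion is as even as possible. This is a measure-theoretic version of the lexicographically optimal flows of Megiddo and Fujishige [Me, Fu]. Its optimality condition constrains *all* branches, including those it does not use. A Brunn–Minkowski inequality for sets then gives concavity along individual trajectories.

Transport between levels, and optimization of the relative thickness of layers, come from [CS, Ca, CM1]. For isoperimetry we follow the Heintze–Karcher strategy of [Gr, Mi], with a penalization in the spirit of [CL]. We minimize the volume of an $r$-neighbourhood, so no regularity theory is needed.

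## 2. A midpoint inequality

Write $|\mu|$ for the total mass of $\mu$. Let $s_k$ solve $s''+ks=0$ with $s(0)=0$ and $s'(0)=1$. Put $\beta_t(\ell)=s_{K/N}(t\ell)/s_{K/N}(\ell)$, with value $\infty$ if $K\ell^2\ge N\pi^2$. Let
$$U(\mu)=\int\varrho^{1-1/N}dm,$$
where $\varrho$ is the density of the absolutely continuous part of $\mu$.

The condition $\mathsf{CD}^*(K,N)$ gives the following. For boundedly supported measures $\mu_i=\varrho_im$ of equal finite mass, there are a $W_2$-optimal coupling $\pi$ and a $W_2$-geodesic $\mu_t\ll m$ with
$$U(\mu_t)\ge\int\Big[\beta_{1-t}(d(x,y))\varrho_0(x)^{-1/N}+\beta_t(d(x,y))\varrho_1(y)^{-1/N}\Big]d\pi.\tag{2.1}$$

We assume this condition from now on and use some standard facts [St, BS]. The space $X$ is proper and geodesic, and $m$ has no atoms. Every $W_2$-geodesic is represented by a measure on geodesics whose endpoints are optimally coupled. The functional $U$ is weakly upper semicontinuous on measures supported in a fixed compact set. By Hölder's inequality,
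$$U(\mu)\le|\mu|^{1-1/N}m(Z)^{1/N}\quad\text{if $\mu$ is concentrated on }Z.\tag{2.2}$$

Fix a 1-Lipschitz function $u$. Write $x\preceq y$ if $u(y)-u(x)=d(x,y)$. This is a closed partial order. Put
$$R_\tau=\{(x,y):x\preceq y,\ d(x,y)=\tau\},$$
and let $R_\tau(C)$ and $R_\tau^{-1}(C)$ be the forward and backward images of a set $C$.

**Lemma 1.** *Suppose that compactly supported measures $\mu_0,\mu_1$ have a coupling concentrated on $\{x\preceq y\}$ under which the law of $(u(x),u(y))$ is a monotone coupling on the line. Then every optimal coupling is concentrated on $\{x\preceq y\}$ and gives $(u(x),u(y))$ the same law.*

*Proof.* Every coupling satisfies
$$\int d(x,y)^2\ge\int(u(y)-u(x))^2\ge W_2^2(u_\#\mu_0,u_\#\mu_1).$$
The given coupling attains equality in both places, so every optimal one does. The optimal coupling on the line is unique. ∎

For small $\tau>0$ define
$$c_\tau=s_{K/N}'(\tau)^{N/n}=1-\tfrac12\kappa\tau^2+O(\tau^4),\qquad \Gamma_\tau(a,b)=\Big(\frac{a^{1/n}+b^{1/n}}{2c_\tau}\Big)^n,$$
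$$Z_\tau(\mu_0,\mu_1)=R_\tau(\operatorname{supp}\mu_0)\cap R_\tau^{-1}(\operatorname{supp}\mu_1).$$

**Lemma 2.** *Let $a,b>0$. Suppose that $\mu_0\le m/a$ and $\mu_1\le m/b$ have compact support and admit a coupling on $R_{2\tau}$. Then*
$$m(Z_\tau(\mu_0,\mu_1))\ge|\mu_0|\,\Gamma_\tau(a,b).$$

*Proof.* Represent the geodesic in (2.1) by a measure $\Pi$ on curves. By Lemma 1 these have length $2\tau$, and $u(\gamma_s)=u(\gamma_0)+s$ in the arclength parameter. Let $\mu^s=\varrho^sm$ be the law of $\gamma_s$.

*Step 1: continuity at the endpoints.* As $s\to0$, (2.1) gives $\liminf U(\mu^s)\ge U(\mu_0)$. Semicontinuity gives $\limsup U(\frac12(\mu^s+\mu_0))\le U(\mu_0)$. Hence the nonnegative function
$$\Big(\frac{\varrho^s+\varrho_0}2\Big)^{1-1/N}-\frac{(\varrho^s)^{1-1/N}+\varrho_0^{1-1/N}}2$$
tends to zero in $L^1$. By strict concavity $\varrho^s\to\varrho_0$ in measure. By Scheffé's lemma $\mu^s\to\mu_0$ in total variation. Likewise $\mu^s\to\mu_1$ in total variation as $s\to2\tau$.

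*Step 2: compression into thin layers.* Put $\theta_0=a^{1/n}/(a^{1/n}+b^{1/n})$ and $\theta_1=1-\theta_0$. Fix a small $\varepsilon>0$ and $\xi\in[0,\varepsilon)$. For a curve $\gamma$, let $l$ be the least point of $\xi+\varepsilon\mathbb Z$ with $l\ge u(\gamma_0)$. Choose $\zeta$ uniformly in $[0,\varepsilon)$, independently of $\gamma$. Let $\mu_0',\mu_1'$ be the laws of the points of $\gamma$ at the levels
$$u=l+\theta_0\zeta\qquad\text{and}\qquad u=l+2\tau-2\varepsilon+\theta_1\zeta.$$
These points lie within $2\varepsilon$ of the respective endpoints of $\gamma$. Their coupling satisfies the hypothesis of Lemma 1.

Since $u(\gamma_0)=u(\gamma_s)-s$, the indicator of the event $u(\gamma_s)\in[l,l+\theta_0\varepsilon)$ has the form $\chi(s,\gamma_s)$. Thus
$$\mu_0'=\frac1{\theta_0\varepsilon}\int_0^{2\varepsilon}\chi(s,\cdot)\,\mu^s\,ds.$$
For fixed $z$, the condition $\chi(s,z)=1$ determines $l$ and forces $u(z)-s\in(l-\varepsilon,l]$. So $\int\chi(s,z)\,ds\le\varepsilon$. By Step 1, $\mu_0'$ has a density bounded by $1/(a\theta_0)$ plus a function whose integral is $o(1)$ as $\varepsilon\to0$, uniformly in $\xi$. Truncating this density at $1/(a\theta_0)$, and arguing in the same way for $\mu_1'$, we get
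$$U(\mu_0')\ge(a\theta_0)^{1/N}|\mu_0|-o(1),\qquad U(\mu_1')\ge(b\theta_1)^{1/N}|\mu_0|-o(1).$$

*Step 3: the new midpoint.* Let $Z^\varepsilon$ be the set of $z$ such that $x\preceq z\preceq y$ for some $x\in\operatorname{supp}\mu_0$ and $y\in\operatorname{supp}\mu_1$, with $d(x,z)$ and $d(z,y)$ within $2\varepsilon$ of $\tau$. These compact sets decrease to $Z=Z_\tau(\mu_0,\mu_1)$ as $\varepsilon\downarrow0$.

By Lemma 1, the midpoint of any geodesic from $\mu_0'$ to $\mu_1'$ is concentrated on
$$Z^\varepsilon\cap\{u\in\xi+\tau+\varepsilon\mathbb Z+[0,\varepsilon/2)\}.$$
Averaging over $\xi$, we can choose $\xi$ so that this set has measure at most $m(Z^\varepsilon)/2$. All transport distances are $2\tau+O(\varepsilon)$. Apply (2.1) and (2.2) and let $\varepsilon\to0$:
$$\Big(\frac{m(Z)}{2|\mu_0|}\Big)^{1/N}\ge\frac{(a\theta_0)^{1/N}+(b\theta_1)^{1/N}}{2s_{K/N}'(\tau)}=\frac{(a^{1/n}+b^{1/n})^{n/N}}{2s_{K/N}'(\tau)}.$$
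This is the claim. ∎

**Lemma 3.** *If $C\subset R_{2\tau}(X)$ is compact and $m(C)>0$, then $m(R_\tau^{-1}(C))>0$.*

*Proof.* Let $\mu_1=m|_C$. Let $\mu_0$ be its image under a measurable choice of $R_{2\tau}$-predecessor. Approximate $\mu_0$ weakly by absolutely continuous measures of the same mass, with uniformly bounded supports. The midpoints supplied by (2.1) satisfy $U\ge c>0$, because of the term containing $\varrho_1$.

A weak limit $\mu$ of these midpoints is a midpoint of $\mu_0$ and $\mu_1$, and $U(\mu)\ge c$. By Lemma 1 it is concentrated on $R_\tau^{-1}(C)$. Now use (2.2). ∎

## 3. Discrete needles

We use the following consequence of Kellerer's duality theorem [Kel]; see [BGMS, Proposition 2.1]. If a Borel subset of a product of two Polish probability spaces is null for every coupling, then it is contained in $\{x\in N_1\}\cup\{y\in N_2\}$ for some null sets $N_1,N_2$.

**Lemma 4.** *Let $\sigma,\sigma'$ be finite compactly supported measures, and let $R\subset X\times X$ be closed. There is a measure $\pi$ on $R$ with marginals $p\sigma$ and $q\sigma'$, where $p,q:X\to[0,1)$ are Borel, such that:*

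* *$p(x)+q(y)=1$ for $\pi$-a.e. $(x,y)$;*
* *$p(x)+q(y)\ge1$ for all $(x,y)\in R\cap(Y\times Y')$, where $Y$ and $Y'$ are sets of full measure for $\sigma$ and $\sigma'$.*

*Proof.* If either measure is zero, take $\pi=0$ and take the corresponding full-measure set to be empty. Otherwise minimize
$$\tfrac12\int p^2d\sigma+\tfrac12\int q^2d\sigma'-|\pi|$$
over nonnegative measures $\pi$ on $R$ with marginals $p\sigma$ and $q\sigma'$, where $p,q\in L^2$. Since $|\pi|\le|\sigma|^{1/2}\|p\|_2$, weak compactness and lower semicontinuity give a minimizer.

The variations $(1+t\phi)\pi$, with $\phi$ bounded, give $p(x)+q(y)=1$ for $\pi$-a.e. $(x,y)$. Both terms are positive $\pi$-a.e. Hence $p<1$ holds $\sigma$-a.e. and $q<1$ holds $\sigma'$-a.e.

Let $\eta$ be the restriction to $R\cap\{p(x)+q(y)<1\}$ of any coupling of the normalized measures. The variation $\pi+t\eta$ gives $\int(p(x)+q(y)-1)\,d\eta\ge0$, so $\eta=0$. Kellerer's theorem now provides $Y$ and $Y'$. ∎

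A *chain* consists of a nonempty interval $J\subset\mathbb Z$, points $(x_j)_{j\in J}$ with consecutive pairs in $R_\tau$, and positive weights $(h_j)_{j\in J}$. We put $h_j=0$ for $j\notin J$.

**Proposition 5.** *Let $(\sigma_j)_{j\in\mathbb Z}$ be finite compactly supported measures with the following property.*

**(M)** *If $a,b>0$, and $\alpha\le\sigma_{j-1}/a$ and $\alpha'\le\sigma_{j+1}/b$ admit a coupling on $R_{2\tau}$, then $\sigma_j(Z_\tau(\alpha,\alpha'))\ge|\alpha|\,\Gamma_\tau(a,b)$.*

*Then there is a $\sigma$-finite measure $Q$ on chains such that $\sigma_j=\int h_j\delta_{x_j}\,dQ$ for all $j$, and almost every chain satisfies*
$$h_{j-1}^{1/n}+h_{j+1}^{1/n}\le2c_\tau h_j^{1/n}\qquad\text{whenever }j-1,j+1\in J.\tag{3.1}$$
*Moreover, for each $j$:*

*(a) If $\sigma_{j+1}(R_\tau(C))>0$ for every compact $C$ with $\sigma_j(C)>0$, then $j\in J$ implies $j+1\in J$, $Q$-a.e.*

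*(b) If $\sigma_{j+1}(R_\tau(C))\ge\lambda\sigma_j(C)$ for every compact $C$, then $h_{j+1}\ge\lambda h_j$, $Q$-a.e.*

*The same statements hold with $j-1$ and $R_\tau^{-1}$ in place of $j+1$ and $R_\tau$.*

*Proof.* Apply Lemma 4 to $\sigma_j,\sigma_{j+1},R_\tau$ to obtain $\pi_j,p_j,q_j$. Put
$$f_j=\frac{p_j}{1-p_j},\qquad g_{j+1}=\frac{q_j}{1-q_j}.$$
There are sets $Y_j$ of full $\sigma_j$-measure such that
$$f_j(x)\,g_{j+1}(y)\ge1\quad\text{on }R_\tau\cap(Y_j\times Y_{j+1}),\tag{3.2}$$
with equality $\pi_j$-a.e.

*Construction.* Start at index $j$ with a point distributed according to $\sigma_j$. Run a Markov chain forward, using the disintegrations of the $\pi_i$ over their first marginals, and stop when $p_i(x_i)=0$. Independently, run it backward using the disintegrations over the second marginals, and stop when $q_{i-1}(x_i)=0$. Call the resulting measure on paths $Q_j$.

On the event $\{j,j+1\in J\}$, the pair $(x_j,x_{j+1})$ has law $\pi_j/p_j(x_j)$ under $Q_j$, and law $\pi_j/q_j(x_{j+1})$ under $Q_{j+1}$. The conditional laws of the remaining points agree. So $Q_{j+1}=f_j(x_j)Q_j$ on this event.

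Let $i(J)$ be the element of $J$ closest to $0$, and put $Q=\sum_iQ_i|_{\{i(J)=i\}}$. Define the weights by $h_{i(J)}=1$ and
$$h_{j+1}=f_j(x_j)h_j,\qquad h_{j-1}=g_j(x_j)h_j\qquad(j\in J).$$
These rules are consistent by the equality in (3.2). Then $h_jQ=Q_j$, which gives the formula for $\sigma_j$.

*Concavity.* Let $a,b>0$ be rational, and suppose that $T=\{g_j\ge a,\ f_j\ge b\}$ has $\sigma_j(T)>0$. Restrict $Q_j$ to $\{x_j\in T\}$, and let $\alpha,\alpha'$ be the laws of $x_{j-1},x_{j+1}$.

On this event $h_j\le h_{j-1}/a$ and $h_j\le h_{j+1}/b$. Hence $\alpha\le\sigma_{j-1}/a$ and $\alpha'\le\sigma_{j+1}/b$. These measures are concentrated on
$$Y_{j-1}\cap\{f_{j-1}\le1/a\}\qquad\text{and}\qquad Y_{j+1}\cap\{g_{j+1}\le1/b\}.$$
After discarding paths of arbitrarily small total mass $\eta$, we may assume that their supports lie in these sets.

By (3.2), *every* point of $Z_\tau(\alpha,\alpha')\cap Y_j$ belongs to $T$. So (M) gives
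$$\sigma_j(T)\ge(\sigma_j(T)-\eta)\,\Gamma_\tau(a,b).$$
Thus $\Gamma_\tau(a,b)\le1$. It follows that $\Gamma_\tau(g_j,f_j)\le1$ at $\sigma_j$-a.e. point where $f_j,g_j>0$. This is (3.1).

*Proof of (a).* For compact $C\subset Y_j\cap\{f_j=0\}$, (3.2) shows that $R_\tau(C)$ is $\sigma_{j+1}$-null. Hence $f_j>0$ a.e.

*Proof of (b).* Let $0<\lambda'<\lambda$ and $T=\{f_j\le\lambda'\}$. By (3.2) and inner regularity,
$$\lambda\sigma_j(T)\le\sigma_{j+1}(\{g_{j+1}\ge1/\lambda'\})\le\lambda'\sigma_j(T).$$
The second inequality holds because a chain with $g_{j+1}(x_{j+1})\ge1/\lambda'$ has $x_j\in T$ and $h_{j+1}\le\lambda'h_j$. So $\sigma_j(T)=0$.

The backward statements follow by symmetry. ∎

## 4. Proof of Theorem A

Let $u=d(\cdot,S)$ and fix $x_*\in X$. The set $X_\tau=\{d(\cdot,x_*)+u\le1/\tau\}$ is compact and contains all $\preceq$-predecessors of its points. Let $\sigma_j$ be the restriction of $m$ to
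$$X_\tau\cap\{j\tau<u\le(j+1)\tau\}$$
for $j\ge0$, and let $\sigma_j=0$ for $j<0$.

Property (M) follows from Lemma 2. Indeed, by inner regularity we may assume that the supports of $\alpha,\alpha'$ lie in their slabs, and then $Z_\tau(\alpha,\alpha')$ lies in the middle slab. Let $Q$ be given by Proposition 5. Every point with $u\ge2\tau$ has an $R_{2\tau}$-predecessor. So by Lemma 3 and the backward form of (a), almost every chain begins at index $0$ or $1$.

Join $S$ to the first point of a chain by a shortest geodesic, and join consecutive points by geodesics, all chosen measurably. This gives a curve $\gamma$ with $u(\gamma_t)=t$ on $[0,b_\tau]$, where $b_\tau$ is the level of the last point. Extend $\gamma$ as a constant after $b_\tau$. With $t_j=u(x_j)$ and $\nu=\sum_jh_j\delta_{t_j}$, we have
$$m|_{X_\tau\setminus S}=\int\gamma_\#\nu\,dQ.\tag{4.1}$$

*Passing to the limit.* Choose a continuous $\psi>0$ with $\int\psi\,dm<\infty$. Divide $\nu$ by $\int\psi(\gamma_t)\,d\nu(t)$ and multiply $Q$ by the same factor. This preserves (3.1) and (4.1), and now $|Q|\le\int\psi\,dm$.

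Consider all pairs $(\gamma,\nu)$ in which $\gamma:[0,\infty)\to X$ is 1-Lipschitz, $\nu$ is a Radon measure on $[0,\infty)$ with $\int\psi(\gamma_t)\,d\nu\le1$, and $u(\gamma_t)=t$ on $\operatorname{supp}\nu$. Use locally uniform convergence for $\gamma$ and vague convergence for $\nu$. This space is locally compact and metrizable, and the map $(\gamma,\nu)\mapsto\gamma_0$ is proper. For $\phi\in C_c(X)$, the function $(\gamma,\nu)\mapsto\int\phi(\gamma_t)\,d\nu$ is continuous with compact support.

Along a sequence $\tau\to0$, the measures $Q$ therefore converge vaguely to a finite measure $\mathfrak q$ with
$$m|_{X\setminus S}=\int\gamma_\#\nu\,d\mathfrak q.\tag{4.2}$$

*Identifying the limit.* Every $(\gamma,\nu)\in\operatorname{supp}\mathfrak q$ is a limit of discrete pairs satisfying (3.1), with $\tau\to0$. We may assume $b_\tau\to b\in[0,\infty]$. Then $u(\gamma_t)=t$ on $[0,b)$, so $\gamma$ is a unit-speed geodesic there. If $b=0$, then $\gamma_\#\nu$ is concentrated on $S$. By (4.2) such pairs contribute nothing.

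Suppose $b>0$, and put $k(t_j)=(h_j/\tau)^{1/n}$. Fix $\lambda>0$ with $c_\tau\le\cosh\lambda\tau$ for all small $\tau$. By (3.1) and the discrete maximum principle, any three nodes $t'<t<t''$ satisfy
$$k(t)\ge\frac{k(t')\sinh\lambda(t''-t)+k(t'')\sinh\lambda(t-t')}{\sinh\lambda(t''-t')}.\tag{4.3}$$
Fix $T<\infty$. By (4.3), the maximum of $k$ on $[0,\min\{b_\tau,T\}]$ is at most a constant times its value at any node in the middle third. The masses $\sum_{t_j\le T}\tau k(t_j)^n$ are bounded. Hence $k$ is bounded on this whole interval, uniformly along the sequence.

By (3.1), the second differences of $k$ are then at most $C\tau^2$. So a subsequence of the piecewise linear interpolants converges locally uniformly on $(0,b)$, and the limit satisfies $k''+\kappa k\le0$ in distributions. The uniform bound excludes atoms at the endpoints, so $\nu=k^n\,dt$ on $(0,b)$. By (4.3), either $k>0$ on $(0,b)$ or $k\equiv0$. Discarding the zero measures proves the decomposition.

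*Consequences.* By Sturm comparison, every needle has $b\le\pi/\sqrt\kappa$ if $\kappa>0$, and
$$h(t)/s_\kappa(t)^n\ \text{ is nonincreasing.}\tag{4.4}$$
Taking $S=\{o\}$ and integrating over the needles gives the Bonnet–Myers and Bishop–Gromov inequalities.

For the measure contraction property, contract a set to $o$ along the needles, by $\gamma_\ell\mapsto\gamma_{t\ell}$. By (4.4), the map $\ell\mapsto t\ell$ sends $t\,(s_\kappa(t\ell)/s_\kappa(\ell))^nh(\ell)\,d\ell$ to a measure bounded by $h(\ell)\,d\ell$. Integrating in $\mathfrak q$ gives the defining inequality of $\mathsf{MCP}(K,N)$. ∎

## 5. A Heintze–Karcher inequality

For compact $A$, write
$$A^r=\{d(\cdot,A)<r\},\qquad P_r(A)=m(A^r\setminus A)/r.$$
Call $A$ *$r$-saturated* if $A$ and $B=X\setminus A^r$ are nonempty and $A=\{d(\cdot,B)\ge r\}$. In this case define
$$u_A=d(\cdot,A)\ \text{ on }X\setminus A,\qquad u_A=r-d(\cdot,B)\ \text{ on }A.$$
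Both formulas vanish on $\partial A$ and $X$ is geodesic, so $u_A$ is 1-Lipschitz. Also $A=\{u_A\le0\}$ and $B=\{u_A\ge r\}$.

We say that $A$ has *$r$-curvature in $[\lambda_-,\lambda_+]$* if, for compact $A'\subset A^r$ and as $m(A\Delta A')\to0$,
$$\begin{aligned}m((A')^r\setminus A^r)&\ge(1+r\lambda_--o(1))\,m(A'\setminus A)&&\text{when }A'\supset A,\\ m(A^r\setminus(A')^r)&\le(1+r\lambda_++o(1))\,m(A\setminus A')&&\text{when }A'\subset A.\end{aligned}\tag{5.1}$$

Let $\mathcal J_H(t)=(s_\kappa'(t)+\frac Hns_\kappa(t))^n$ on the maximal interval around $0$ where the bracket is positive, and let $\mathcal J_H=0$ elsewhere.

**Proposition 6.** *Let $r_i\to0$. Let $A_i$ be $r_i$-saturated, with $r_i$-curvature in intervals that converge to a compact interval $[\lambda_-,\lambda_+]$. Suppose $P_{r_i}(A_i)\to P_*<\infty$. Then, along a subsequence, there is a measure $\mathfrak p$ on $[\lambda_-,\lambda_+]$ with $|\mathfrak p|\le P_*$ such that, whenever $0\le t_i\to t<\infty$,*
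$$\limsup_i m(\{-t_i\le u_{A_i}\le0\})\le\iint_{-t}^0\mathcal J_H(s)\,ds\,d\mathfrak p(H),$$
$$\limsup_i m(\{0<u_{A_i}\le t_i\})\le\iint_0^t\mathcal J_H(s)\,ds\,d\mathfrak p(H).$$

*Proof.* We first work with one small $r$ and one set $A$ satisfying (5.1). Put $u=u_A$.

*Step 1: measures on level sets.* Apply Theorem A to $A$ and to $B$. Keep only the needles from $B$ of length greater than $r$, and reparametrize them by $t\mapsto r-t$. All the needles then satisfy $u(\gamma_t)=t$. For a needle from $B$ and $0<t<r$, this follows from $d(\gamma_t,A)\le t$ and $d(A,B)\ge r$.

For $j\ge1$, let $\mathcal N_j$ consist of the needles from $A$ whose open parameter interval contains $jr$. For $j\le0$, define $\mathcal N_j$ in the same way using the needles from $B$. Put
$$\sigma_j=\int_{\mathcal N_j}h(jr)\,\delta_{\gamma_{jr}}\,d\mathfrak q.$$
This measure is supported in the compact set $\{u=jr\}$. It is finite by (4.4), since bounded sets have finite measure. Put
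$$W_j^\varepsilon=\{jr\le u\le jr+\varepsilon\}\quad(j\ge1),\qquad W_j^\varepsilon=\{jr-\varepsilon\le u\le jr\}\quad(j\le0).$$
By (4.4) and dominated convergence, $\varepsilon^{-1}m|_{W_j^\varepsilon}\to\sigma_j$ weakly. Therefore, if compact sets $C_\varepsilon$ decrease to $C$ as $\varepsilon\downarrow0$,
$$\limsup_{\varepsilon\to0}\varepsilon^{-1}m(W_j^\varepsilon\cap C_\varepsilon)\le\sigma_j(C).\tag{5.2}$$

*Step 2: property (M) with $\tau=r$.* Let $\alpha,\alpha'$ be as in (M). Using their densities with respect to $\sigma_{j\mp1}$, lift them to measures on $\mathcal N_{j\mp1}$ bounded by $h((j-1)r)\mathfrak q/a$ and $h((j+1)r)\mathfrak q/b$. Glue the lifts along the given coupling to obtain a measure on pairs of needles $(\gamma,\gamma')$.

Fix $\eta>0$. After discarding mass at most $\eta$, we may assume that each density is at least $1-\eta$ times its value at $(j\mp1)r$, on a fixed neighbourhood of that parameter. For small $\varepsilon$ consider
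$$x=\gamma_{(j-1)r-\varepsilon+\zeta},\qquad y=\gamma'_{(j+1)r+\varepsilon+\zeta}.$$
Here $\zeta$ is distributed by Lebesgue measure on $[0,\varepsilon]$ if $j\ge1$, and on $[-\varepsilon,0]$ if $j\le0$.

We have $(x,y)\in R_{2(r+\varepsilon)}$. The laws of $x$ and $y$ have mass at least $\varepsilon(|\alpha|-\eta)$, and are bounded by $m/((1-\eta)a)$ and $m/((1-\eta)b)$. Their midpoint set lies in $W_j^\varepsilon\cap C_\varepsilon$, where
$$C_\varepsilon=\{d(\cdot,\operatorname{supp}\alpha)\le r+3\varepsilon\}\cap\{d(\cdot,\operatorname{supp}\alpha')\le r+3\varepsilon\}.$$
These sets decrease to $Z_r(\alpha,\alpha')$. Lemma 2 and (5.2) give (M), on letting $\varepsilon\to0$ and then $\eta\to0$. Let $Q$ be the measure on chains from Proposition 5.

*Step 3: the chains cross the gap.* For $j\ge2$, every needle in $\mathcal N_j$ also belongs to $\mathcal N_{j-1}$. By the backward form of (a), $j\in J$ implies $j-1\in J$. Similarly, for $j\le-1$, $j\in J$ implies $j+1\in J$.

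Let $C\subset\{u=0\}$ be compact, and take $A'=A\cup\{d(\cdot,C)\le\varepsilon\}$. Following the needles through $C$ forward and using Fatou's lemma gives $m(A'\setminus A)\ge\varepsilon\sigma_0(C)-o(\varepsilon)$. Also
$$(A')^r\setminus A^r\subset W_1^\varepsilon\cap\{d(\cdot,C)\le r+\varepsilon\}.$$
So (5.1) and (5.2) give $\sigma_1(R_r(C))\ge(1+r\lambda_-)\sigma_0(C)$.

Next let $C\subset\{u=r\}$ be compact, and take $A'=A\setminus C^{r+\varepsilon}$. Following the needles through $C$ backward gives $m(A^r\setminus(A')^r)\ge\varepsilon\sigma_1(C)-o(\varepsilon)$. Also
$$A\setminus A'\subset W_0^\varepsilon\cap\{d(\cdot,C)\le r+\varepsilon\}.$$
Hence $\sigma_1(C)\le(1+r\lambda_+)\sigma_0(R_r^{-1}(C))$.

By (b), almost every chain contains both indices $0$ and $1$, and
$$H:=\frac{h_1/h_0-1}r\in[\lambda_-,\lambda_+].$$
Let $\mathfrak p_r$ be the law of $H$ under $h_0Q$.

*Step 4: the mass of $\mathfrak p_r$.* Under $\min\{h_0,h_1\}Q$, the law of $(x_0,x_1)$ lies on $R_r$. Its marginals are at most $\sigma_0$ and $\sigma_1$, and its mass is $M\ge(1-O(r))|\mathfrak p_r|$.

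Thicken this coupling as in Step 2, now with $x=\gamma_{-\varepsilon+\zeta}$, $y=\gamma'_{r+\zeta}$ and $\zeta\in[0,\varepsilon]$. By Lemma 1, the interpolant at time $t$ lies in $\{t(r+\varepsilon)-\varepsilon\le u\le t(r+\varepsilon)\}$. So by (2.1) and (2.2), every closed slab of $u$-width $\varepsilon$ between the levels $0$ and $r$ has measure at least
$$(1-O(r^2))(1-\eta)\,\varepsilon(M-\eta).$$
Sum over $r/\varepsilon-O(1)$ disjoint slabs, then let $\varepsilon\to0$ and $\eta\to0$. This gives
$$|\mathfrak p_r|\le(1+O(r))P_r(A).\tag{5.3}$$

*Step 5: comparison.* On a chain put $k_j=(h_j/h_0)^{1/n}$. Let $\bar k$ solve
$$\bar k_{j+1}+\bar k_{j-1}=2c_r\bar k_j,\qquad \bar k_0=1,\quad\bar k_1=(1+rH)^{1/n}.$$
By (3.1), $k_{j+1}/k_j\le2c_r-k_{j-1}/k_j$. Induction on these ratios, in both directions, gives $0<k_j\le\bar k_j$ for $j\in J$.

As $r\to0$, we have $\bar k_j=s_\kappa'(jr)+\frac Hns_\kappa(jr)+o(1)$, uniformly for bounded $H$ and $jr$. The zeros of the limit function are simple, and a chain ends before $\bar k$ changes sign. Hence $h_j/h_0\le\mathcal J_H(jr)+o(1)$, and
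$$|\sigma_j|\le\int\mathcal J_H(jr)\,d\mathfrak p_r(H)+o(1).$$
For bounded $jr$, (4.4) gives
$$m(W_j^r)\le r|\sigma_j|\Big(1+\frac C{1+|j|}\Big).$$
Sum over the relevant $j$. The terms $C/(1+|j|)$ contribute $O(r\log(1/r))$, and the gap $\{0<u<r\}$ has measure $O(r)$. The remaining terms are Riemann sums. A weak limit $\mathfrak p$ of the $\mathfrak p_{r_i}$ therefore satisfies both inequalities, and $|\mathfrak p|\le P_*$ by (5.3). ∎

## 6. Proof of Theorem B

The first lemma is a form of the relaxation result of [ADG].

**Lemma 7.** *Let $m(E),P(E)<\infty$ and $\eta>0$. For all small $r$ there is a compact set $A$, contained in a bounded set independent of $r$, with $m(A\Delta E)\le\eta$ and $P_r(A)\le P(E)+\eta$.*

*Proof.* Given $\epsilon>0$, truncation and cutoff give a compactly supported Lipschitz function $f:X\to[0,1]$ with $\|f-1_E\|_1\le\epsilon^2$ and $\int|\nabla f|\,dm<P(E)+\epsilon$. By the reverse Fatou lemma, for small $r$,
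$$\int_0^1P_r(\{f\ge t\})\,dt\le\frac1r\int\Big(\sup_{B_r(x)}f-f(x)\Big)dm(x)\le P(E)+\epsilon.$$
So for some $t\in[\epsilon,1-\epsilon]$, the set $A=\{f\ge t\}$ has $P_r(A)\le(P(E)+\epsilon)/(1-2\epsilon)$. It also has $m(A\Delta E)\le\epsilon$. ∎

Let $\Psi\in C^1(\mathbb R)$ and $\Lambda\ge0$, and suppose $L=\sup|\Psi'|+\Lambda<1/r$. For $E$ of finite measure, define
$$F_r(A)=P_r(A)-\Psi(m(A))+\Lambda\,m(A\Delta E).$$

**Lemma 8.** *The functional $F_r$ has a minimizer among the compact subsets of any compact set $\Omega$. If a minimizer $A$ is nonempty, with $A^r\subset\Omega$ and $A^r\ne X$, then there is an $r$-saturated minimizer $\tilde A$. It has $r$-curvature in $[\Psi'(m(\tilde A))-\Lambda,\ \Psi'(m(\tilde A))+\Lambda]$.*

*Proof.* Write $rF_r(A)=m(A^r)-\Theta(A)$. For $A'\subset A$,
$$0\le\Theta(A)-\Theta(A')\le(1+rL)\,m(A\setminus A').\tag{6.1}$$
If $A_i\to A$ in Hausdorff distance, then $m(A^r)\le\liminf m(A_i^r)$ and $m(A_i\setminus A)\to0$. So $F_r$ is lower semicontinuous, and Blaschke's selection theorem gives a minimizer.

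The set $\tilde A=\{d(\cdot,X\setminus A^r)\ge r\}$ satisfies $A\subset\tilde A\subset A^r$ and $\tilde A^r=A^r$. It is $r$-saturated, and it is a minimizer by (6.1). Comparing $F_r(\tilde A)$ with $F_r(A')$ gives (5.1). ∎

*Proof of Theorem B.* We may assume $v=m(E)\in(0,1)$ and $P(E)<\infty$. Take $\Omega=X$, $\Lambda=0$, and $\Psi(s)=-M(s-v)^2$ on $[0,1]$, with $M$ large. By Lemma 7, $\limsup_{r\to0}\min F_r\le P(E)$. So minimizers satisfy
$$P_r(A)+M(m(A)-v)^2\le P(E)+o(1).$$
For large $M$ and small $r$, they are nonempty and have $A^r\neq X$. Thus Lemma 8 applies.

Along a sequence $r\to0$, the saturated minimizers satisfy $m(A)\to v_M$, $-\min u_A\to a$ and $\max u_A\to b$. Here $a+b\le D$, and $v_M\to v$ as $M\to\infty$. Proposition 6, with the single curvature value $H=\Psi'(v_M)$, gives
$$v_M\le P(E)\int_{-a}^0\mathcal J_H,\qquad1-v_M\le P(E)\int_0^b\mathcal J_H.$$
Put $P'=P(E)\max\{v/v_M,(1-v)/(1-v_M)\}$. After decreasing $a$ and $b$, the function $P'\mathcal J_H$ is a $\mathsf{CD}(K,N)$ probability density on $(-a,b)$ that gives mass $v$ to $(-a,0)$. This subinterval has perimeter $P'$. Hence $P'\ge I_{K,N,D}(v)$. Let $M\to\infty$. ∎

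**Corollary 9.** *In setting (S), every Lipschitz function $f$ satisfies*
$$\operatorname{Var}_m(f)\le\frac1N\int|\nabla f|^2dm,\qquad\operatorname{Ent}_m(f^2)\le\frac2N\int|\nabla f|^2dm,$$
*and, if $N>2$,*
$$\|f\|_{2N/(N-2)}^2\le\|f\|_2^2+\frac4{N(N-2)}\int|\nabla f|^2dm.$$

*Proof.* This is the usual symmetrization. Let $F(\lambda)=m(\{f<\lambda\})$, and let $f^*$ be the nondecreasing function on $([0,\pi],w\,dt)$ with the same law as $f$. Theorem B and the coarea inequality for truncations of $f$ give
$$f_\#(|\nabla f|\,m)\ge I(F(\lambda))\,d\lambda.$$
In particular $(V^{-1}\circ F)'\ge1/\operatorname{Lip}f$ a.e. on the range of $f$, so $f^*$ is Lipschitz. The right side equals $f^*_\#((f^*)'w\,dt)$, and $(f^*)'$ is a.e. a function of $f^*$. The conditional Jensen inequality gives $\int|(f^*)'|^2w\,dt\le\int|\nabla f|^2dm$. The three inequalities are classical on $([0,\pi],w\,dt)$; see [BGL]. ∎

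## 7. Proof of Theorem C

In case (E), rescale $d$ and $m$ so that $\omega_N\mathsf{AVR}=1$ and $v=1$. Constants below depend only on $N$ and $v$. In both settings Bishop–Gromov gives
$$m(B_t(x))/V(t)\ \text{ is nonincreasing in $t$ and at least }1.\tag{7.1}$$
For nonempty compact $A$, the nondecreasing function $s\mapsto m(A^s)$ has derivative at least $m^+(A^s)\ge I(m(A^s))$ a.e., by Theorem B or by [BK]. Therefore
$$P_r(A)\ge\frac1r\int_0^rI(m(A^s))\,ds,\qquad\text{and in case (E)}\quad m(A^r)^{1/N}\ge m(A)^{1/N}+r.\tag{7.2}$$
With Lemma 7, this also confirms that $\delta(E)\ge0$ for unbounded $E$.

### Part 1: stability

Fix a small $\delta>0$ with $\delta(E)\le\delta$, and put $\vartheta=1/\max\{N,2\}$.

*Step 1: a nearby set with almost constant curvature.* Take $\Lambda=\sqrt\delta$. Let $\Psi$ be $I$ multiplied by a fixed smooth cutoff that takes values in $[0,1]$, equals $1$ near $v$, and has compact support in $(0,m(X))$.

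By Lemma 7, for all small $r$ there are sets with $F_r\le C\delta$ inside a fixed ball $B_{R_0}(x_*)$. Enlarge $R_0$ so that $m(E\setminus B_{R_0}(x_*))\le\sqrt\delta$. Take $\Omega=X$ in case (S), and $\Omega=\overline B_{R_0+2}(x_*)$ in case (E).

A minimizer $A$ has $P_r(A)\le C$. So (7.2) gives $P_r(A)\ge\Psi(m(A))-o(1)$ as $r\to0$. Since $F_r(A)\le C\delta$, for small $r$ we obtain
$$m(A\Delta E)\le C\sqrt\delta,\qquad P_r(A)\le I(m(A))+C\delta.\tag{7.3}$$
In particular $A\ne\emptyset$ and $A^r\ne X$.

In case (E) we must also check that $A^r\subset\Omega$. For $R\ge R_0$ put
$$g(R)=m(A\setminus\overline B_R(x_*))^{1/N}\le C\delta^{1/(2N)}.$$
Let $A_1=A\cap\overline B_R(x_*)$ and $A_2=A\setminus\overline B_{R+2r}(x_*)$. Their $r$-neighbourhoods are disjoint. Minimality and (6.1) give
$$m(A_2^r)\le m(A^r\setminus A_1^r)\le(1+rL)g(R)^N.$$
If $A_2\ne\emptyset$, then (7.2) yields $g(R+2r)+r\le(1+rL)g(R)$. For small $\delta$ this gives $g(R+2r)\le g(R)-r/2$. Starting from $R_0$, this can happen at most $2g(R_0)/r$ times. Hence $A\subset\overline B_{R_0+1}(x_*)$, as required.

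By Lemma 8 we may take $A$ to be $r$-saturated. Let $a_r=-\min u_A$. Then $A$ contains an open ball of radius $a_r$, so $a_r$ is bounded by (7.1). Along a sequence $r\to0$, we may assume that $a_r\to a$, that $P_r(A)$ converges, and that $m(A)\to v'=V(\rho')$. Here $|\rho'-\rho|\le C\sqrt\delta$.

Proposition 6 gives a measure $\mathfrak p$ on $[I'(v')-\sqrt\delta,\ I'(v')+\sqrt\delta]$ with $|\mathfrak p|\le I(v')+C\delta$.

*Step 2: the inradius.* Parametrize the curvature values by $H=w'(s)/w(s)=I'(V(s))$. Then
$$|s-\rho'|\le C\sqrt\delta,\qquad\mathcal J_H(t)=w(s+t)/w(s).$$
Put $d\nu(s)=d\mathfrak p/w(s)$ and
$$e=\int V((s-a)_+)\,d\nu(s).$$
Let $G(x)=1-x$ in case (S), and $G\equiv1$ in case (E). Proposition 6 gives
$$\int V(s)\,d\nu\ge v'+e,\qquad\int G(V(s))\,d\nu\ge G(v').\tag{7.4}$$
The first inequality is the inner estimate with $t=a$. In case (S), the second is the outer estimate with $t=\pi$. In case (E), (7.1) and the outer estimate give
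$$t^N-v'\le\int\big((s+t)^N-s^N\big)\,d\nu(s),$$
and we divide by $t^N$ and let $t\to\infty$. In both cases $1\le|\nu|\le C$.

Let $\ell$ be the tangent line to $I$ at $v'$. It has the form $\ell(x)=c_1x+c_2G(x)$, with $c_1,c_2$ positive and bounded away from zero. This follows from strict concavity in case (S), and from $I(x)=Nx^{1-1/N}$ in case (E). On the support of $\nu$, Taylor's formula gives $w(s)=I(V(s))\ge\ell(V(s))-C\delta$. By (7.4),
$$I(v')+C\delta\ge\int w\,d\nu\ge c_1(v'+e)+c_2G(v')-C\delta=I(v')+c_1e-C\delta.$$
The curvature errors of order $\sqrt\delta$ have cancelled, and we conclude that $e\le C\delta$. Since $V(t)\ge ct^N$ in the relevant range,
$$a\ge\rho-C\sqrt\delta-C\delta^{1/N}.$$

*Step 3: conclusion.* For small $r$ in our sequence, $A$ contains a ball $B_{a'}(o)$ with $a'=\rho-C\delta^\vartheta$. By (7.1) and (7.3),
$$v-C\delta^\vartheta\le m(B_{a'}(o))\le m(A)\le v+C\sqrt\delta.$$
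Also $m(B_\rho(o))\le m(B_{a'}(o))V(\rho)/V(a')$. Together with (7.3), these give
$$m(E\Delta B_\rho(o))\le C\delta^\vartheta.$$

If $\delta(E)>0$, take $\delta=\delta(E)$. If $\delta(E)=0$, let $\delta\to0$. The resulting balls eventually intersect one another, so a subsequence of their centres converges to a point $o$. Spheres are null by Theorem A, so $E=B_\rho(o)$ up to a null set.

### Part 2: rigidity

Apply Theorem A to $S=\{o\}$, and extend each density $h$ by zero. By (4.4), each ratio $h/w$ is nonincreasing on $\{w>0\}$. So is $\phi(t)=\int h(t)/w(t)\,d\mathfrak q$.

Since $m(B_\rho(o))=V(\rho)$, the $w$-weighted average of $\phi$ on $(0,\rho)$ is $1$. In case (S), its average on $(\rho,\pi)$ is also $1$. In case (E), $\phi(t)\to1$ as $t\to\infty$. Either way $\phi\equiv1$. Hence $h/w$ is constant on $\{w>0\}$ for almost every needle, which gives the stated representation of $m$.

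Suppose $o'$ is another centre. By full support, the two closed balls of radius $\rho$ coincide. For a needle from $o$ and $t<\rho<t'$, we have $d(o',\gamma_{t'})>\rho$. Letting $t'\downarrow\rho$ gives $d(o',\gamma_t)\ge t$. So $d(o',\cdot)\ge d(o,\cdot)$ a.e. on the ball, and by continuity on its closure. Evaluating at $o'$ gives $o'=o$.

### Part 3: optimality

Let $N\ge2$. Consider the convex domains
$$X_\varepsilon=\{x\in\mathbb R^2:|x_2|\le x_1,\ x_1\ge\varepsilon\}\qquad\text{in case (E)},$$
$$X_\varepsilon=\{x\in\mathbb S^2:|x_2|\le x_1,\ x_1\ge\varepsilon x_3\}\qquad\text{in case (S)}.$$
Give them the measure $x_1^{N-2}\,d\mathrm{area}$, normalized in case (S). We have $\nabla^2x_1=0$ in the plane and $\nabla^2x_1=-x_1g$ on the sphere. So these spaces are $\mathsf{RCD}(0,N)$ and $\mathsf{RCD}(N-1,N)$, respectively.

Each is a sector from which a neighbourhood of the vertex $p$ has been removed, where $p=0$ or $p=e_3$. The removed part has measure $O(\varepsilon^N)$. In polar coordinates $(t,\varphi)$ about $p$, with $|\varphi|\le\pi/4$, the measure is proportional to $w(t)\cos^{N-2}\varphi\,dt\,d\varphi$.

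Fix $v=V(\rho)$, and let $E_\varepsilon=X_\varepsilon\cap\{t<\rho_\varepsilon\}$ have measure $v$. Then
$$\rho_\varepsilon=\rho+O(\varepsilon^N),\qquad\delta(E_\varepsilon)=O(\varepsilon^N).$$

Suppose that $m(E_\varepsilon\Delta B_{s_\varepsilon}(o_\varepsilon))=o(\varepsilon)$ along a sequence, with $o_\varepsilon\in X_\varepsilon$. The balls converge in measure to the sector $\{t<\rho\}$, so $o_\varepsilon\to p$ and $s_\varepsilon\to\rho$. Let $(d_\varepsilon,\varphi_\varepsilon)$ be the polar coordinates of $o_\varepsilon$. Because the vertex was removed, $d_\varepsilon\ge c\varepsilon$.

The boundary of the ball is the graph
$$t=s_\varepsilon+d_\varepsilon\cos(\varphi-\varphi_\varepsilon)+O(d_\varepsilon^2).$$
The functions $1,\cos\varphi,\sin\varphi$ are linearly independent, so
$$m(E_\varepsilon\Delta B_{s_\varepsilon}(o_\varepsilon))\ge c\int_{-\pi/4}^{\pi/4}\big|s_\varepsilon-\rho_\varepsilon+d_\varepsilon\cos(\varphi-\varphi_\varepsilon)\big|\,d\varphi-O(d_\varepsilon^2)\ge c'\varepsilon.$$
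This is a contradiction. Thus $E_\varepsilon$ differs from every ball by measure at least $c\varepsilon$, while its deficit is $O(\varepsilon^N)$. No exponent greater than $1/N$ is possible. ∎
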